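\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}} \def\F{\mathbb{F}} \def\PP{\mathbb{P}}
\def\R{\mathcal{R}}
\def\xy{\langle\!\langle x,y\rangle\!\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title[Dwork's congruence and Galois coinvariants]{Multiple Harmonic Sums, Dwork's Congruence and Galois Coinvariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest quotient of the motivic fundamental group of $\PP^1\setminus\{0,1,\infty\}$ on which the unipotent motivic Galois group acts trivially. It has cohomological dimension two, with one relation for each odd zeta value, and its enveloping algebra has Hilbert series $(1-q^2)/(1-q-q^2)^2$. In elementary terms, this classifies the systems of multiple polylogarithms which satisfy Dwork's congruence, up to bounded denominators, at every prime; it suffices to test the prime $2$. The proof rests on a closed formula for the $2$-adic Frobenius modulo $4$. Brown's theorem that the motivic Lie algebra acts faithfully is a short corollary. We also show that Rosen's Uniqueness Conjecture for Wolstenholme-type congruences is equivalent to a single estimate: the mod $p$ analogue of our algebra has growth rate at most the golden ratio. We do not prove that conjecture.
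\end{abstract}
\maketitle

\section{Introduction}

Wolstenholme \cite{Wo} showed in 1862 that $1+\frac12+\dots+\frac1{p-1}\equiv0\pmod{p^2}$ for primes $p\ge5$. In 1900 Glaisher \cite{Gl} found the next digit: modulo $p^3$ the sum is $-\frac13B_{p-3}p^2$, where $B_n$ is the $n$-th Bernoulli number. Many later congruences of this kind involve the \emph{multiple harmonic sums}
\[
H(\lambda_1,\dots,\lambda_j;n)=\sum_{n\ge i_1>\dots>i_j\ge1}\frac1{i_1^{\lambda_1}\cdots i_j^{\lambda_j}}.
\]
For integers $\kappa$ and $n\ge0$, Rosen \cite{Ro} found integers $b_{j,n}(\kappa)$ such that
\begin{equation}\label{rosen}
\binom{\kappa p-1}{p-1}\equiv\sum_{j=0}^nb_{j,n}(\kappa)\,p^jH(\{1\}^j;p-1)\pmod{p^{2n+3}}
\end{equation}
for all $p\ge2n+5$. His \emph{Uniqueness Conjecture} says that no other rational coefficients make \eqref{rosen} true for all large $p$, even modulo $p^{2n+2}$.

Two questions arise for any such family. Which congruences are forced by geometry? Are there any others? We answer the first question for a noncommutative family whose first case is Wolstenholme's theorem. The answer turns Rosen's form of the second question into a statement about a growth rate.

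\subsection{Main result}

Let $T=\Q\langle x,y\rangle$ be the free associative algebra, graded by word length, and put $z=-x-y$. The multiple polylogarithms
\[
\Li_{\lambda_1,\dots,\lambda_j}(t)=\sum_{n\ge1}\frac{H(\lambda_2,\dots,\lambda_j;n-1)}{n^{\lambda_1}}\,t^n
\]
have the generating series
\[
L(t;x,y)=1+\sum_{j\ge1}\ \sum_{\lambda_1,\dots,\lambda_j\ge1}(-1)^j\Li_{\lambda_1,\dots,\lambda_j}(t)\,e_{\lambda_1,\dots,\lambda_j},
\]
where $e_\emptyset=1$ and $e_{\lambda_1,\dots,\lambda_j}=\ad_x^{\lambda_1-1}(y\,e_{\lambda_2,\dots,\lambda_j})$. It is the unique power series solution of
\begin{equation}\label{KZ}
dL=\Big(x\frac{dt}t+y\frac{dt}{t-1}\Big)L-Lx\frac{dt}t,\qquad L|_{t=0}=1.
\end{equation}
For a prime $p$, form the \emph{Dwork quotient}
\[
D_p(t)=L(t;x,y)\,L(t^p;x/p,y/p)^{-1}.
\]
Dwork's congruence is the assertion that this is $p$-integral. It holds for the terms linear in $y$, whose coefficients are multiples of $\Li_k(t)-p^{-k}\Li_k(t^p)$. The coefficient of $t^p$ in $D_p$ is
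\[
\sum_{j\ge2}\ \sum_{\lambda_1,\dots,\lambda_j}(-1)^j\,\frac{H(\lambda_2,\dots,\lambda_j;p-1)}{p^{\lambda_1}}\,e_{\lambda_1,\dots,\lambda_j}.
\]
For $p\ge5$ this is $p$-integral in degrees at most $3$, by Wolstenholme's theorem. In degree $4$, the congruences of \cite{Gl,Zh} show that its polar part is
\[
\frac{B_{p-3}}{3p}\,[y,[z,[z,y]]].
\]
So Dwork's congruence can hold only after we impose relations on $x$ and $y$.

\begin{definition}
A homogeneous two-sided ideal $J\subset T$ is a \emph{Dwork ideal at $p$} if, for every $w$ and every linear form $f$ on $T_w$ vanishing on $J_w$, the series $f(D_p)\in\Q[[t]]$ has $p$-adically bounded coefficients. A word in the letters $z,y$ is \emph{normal} if no factor $zz$ occurs to the left of a factor $yy$.
\end{definition}

The unipotent Galois group of mixed Tate motives over $\Z$ acts on the fundamental group of $\PP^1\setminus\{0,1,\infty\}$, based at the unit tangent vector at $0$. Its Lie algebra therefore acts on $T$. The image $\mathfrak g$ is generated by derivations $\sigma_3,\sigma_5,\sigma_7,\dots$ which kill $x$ (see Theorem \ref{input}). Put
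\[
r_k=\sigma_k(y)\in T_{k+1},\qquad I=(r_3,r_5,r_7,\dots),\qquad A=T/I.
\]
The $r_k$ are Lie polynomials, and $A$ is the enveloping algebra of
\[
\mathfrak c=\mathrm{Lie}(x,y)/(r_3,r_5,\dots).
\]
This is the largest quotient of the free Lie algebra on which $\mathfrak g$ acts trivially. We call it the Lie algebra of \emph{Galois coinvariants}.

\begin{theorem}[Galois Coinvariants]\label{main}
The normal words form a basis of $A$, and
\[
\sum_{w\ge0}\dim A_w\,q^w=\frac{1-q^2}{(1-q-q^2)^2}.
\]
The Lie algebra $\mathfrak c$ has cohomological dimension two, and the relations $r_3,r_5,\dots$ give a basis of $H_2(\mathfrak c,\Q)$.
\end{theorem}

\begin{theorem}[Dwork Congruences]\label{dwork}
For a homogeneous ideal $J\subset T$, the following are equivalent:
\begin{enumerate}[(i)]
\item $J$ is a Dwork ideal at every prime;
\item $J$ is a Dwork ideal at $2$;
\item $J$ contains $I$.
\end{enumerate}
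\end{theorem}

Both theorems are unconditional.

\subsection{The dimensions}

Let $\tau=(1+\sqrt5)/2$, and let $\ell_d=\tau^d+(-\tau)^{-d}$ be the Lucas numbers. Theorem \ref{main} and the Poincar\'e--Birkhoff--Witt theorem give
\[
\dim\mathfrak c_w=\frac2w\sum_{d\mid w}\mu(w/d)\,\ell_d\quad(w\ne2),\qquad\dim\mathfrak c_2=1.
\]
The first values are in Table 1. Although there are infinitely many relations, $\dim A_w$ has order $w\tau^w$.

\begin{table}[h]
\caption{Dimensions in degree $w$}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
\hline
$w$&1&2&3&4&5&6&7&8&9&10\\ \hline\hline
$T$&2&4&8&16&32&64&128&256&512&1024\\ \hline
$A$&2&4&8&15&28&51&92&164&290&509\\ \hline
$\mathrm{Lie}(x,y)$&2&1&2&3&6&9&18&30&56&99\\ \hline
$\mathfrak c$&2&1&2&2&4&4&8&10&16&22\\ \hline
\end{tabular}
\end{table}

\subsection{Uniqueness conjecture}

Let $\varphi_p$ be the unipotent part of the crystalline Frobenius, recalled in Theorem \ref{input}. We shall see that $J$ is a Dwork ideal at $p$ exactly when $\varphi_p(y)\equiv y\pmod J$. For large $p$, the degree $w$ part of $\varphi_p(y)-y$ is divisible by $p^{w-1}$ \cite{Ch}. The next definition asks only that its first digit vanish.

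\begin{definition}
A homogeneous ideal $J\subset T$ is a \emph{Wolstenholme ideal} if, for every $w$ and every linear form $f$ on $T_w$ vanishing on $J_w$, we have $f(\varphi_p(y)-y)\in p^w\Z_p$ for all but finitely many $p$.
\end{definition}

The forms $f$ with this property are a vector space, so an intersection of Wolstenholme ideals is again one. Let $I_0$ be the smallest. Then $I_0\subset I$.

\begin{theorem}[Golden Ratio Criterion]\label{golden}
The following are equivalent:
\begin{enumerate}[(i)]
\item the Uniqueness Conjecture holds for all $n$ and $\kappa$;
\item for each odd $k\ge3$, infinitely many primes $p$ do not divide $B_{p-k}$;
\item $I_0=I$;
\item $\limsup_{w\to\infty}\big(\dim(T/I_0)_w\big)^{1/w}\le\tau$.
\end{enumerate}
\end{theorem}

Thus the failure of (ii) for one $k$, however large, would change an exponential growth rate. We have not been able to prove (iv), so the Uniqueness Conjecture remains open. The case $k=3$ of (ii) was recently proved by Bachmann \cite{Ba}, using a method of Matsusaka \cite{Mat}.

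\subsection{Extensions of results}

Theorem \ref{main} strengthens Brown's theorem \cite{Br1} that $\mathfrak g$ is free on the $\sigma_k$, formerly the Deligne--Ihara conjecture. We do not use Brown's theorem, and we deduce it in Section \ref{secfree}. Our main tool, Theorem \ref{modfour}, gives $\varphi_2$ modulo $4$ in all degrees at once.

\subsection{Related results}

The Galois and Frobenius actions considered here go back to Deligne \cite{De}. Hain and Matsumoto \cite{HM} studied their $\ell$-adic counterpart. As far as we know, the size of the coinvariant quotient had not been determined.

Our lower bound for $\dim A_w$ is the Golod--Shafarevich inequality \cite{GS}. The work lies in proving equality. In Anick's terminology \cite{An}, we show that the $r_k$ are \emph{strongly free}. The use of non-overlapping leading words for this purpose is due to Anick, and Labute \cite{La} applied strong freeness to Galois groups.

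The prime $2$ already plays a special role in \cite{Br1}. Reduction modulo $2$ is also central to the recent proof of the Deligne--Drinfeld conjecture \cite{OA}, to the accounts of it by Willwacher \cite{Wi} and Markarian \cite{Mar}, and to Hirose's work on the Hoffman basis \cite{Hi}. Squares of generators and restricted Lie algebras appear in that circle of ideas, as they do in Section \ref{secalg}. Those papers bound the space of solutions of the associator equations, whereas we need a lower bound for the ideal that the motivic solutions generate. We use none of their results. The comparison of two Frobenius lifts by Taylor's formula in Section \ref{sectwo} is standard in crystalline theory; compare \cite{DI,Ch}.

\section{Representing Dwork's Congruence in Terms of Frobenius}

We extend homogeneous ideals to $\Q_p\xy$ without changing notation. A series in $\Q_p[[t]]\xy$ is \emph{bounded} if the coefficient of each word has $p$-adically bounded Taylor coefficients. Boundedness modulo $J$ is defined in the same way, using a homogeneous basis of $T/J$. For $u,v\in\Q_p\xy$ without constant term, put
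\[
Q_p(u,v)=L(t;px,pu)\,L(t^p;x,v)^{-1}.
\]
The degree $w$ part of $Q_p(y,y)$ is $p^w$ times that of $D_p$.

The following known theorem is all that we need from the theory of motives.

\begin{theorem}\label{input}
\begin{enumerate}[(i)]
\item The Lie algebra $\mathfrak g$ is generated by derivations $\sigma_k$, for odd $k\ge3$, with $\sigma_k(x)=0$ and $\sigma_k(y)=[y,\psi_k]$. Here $\psi_k$ is a Lie polynomial of degree $k$, equal to $\ad_x^{k-1}y$ modulo terms of higher degree in $y$.
\item For each prime $p$ there is a group-like series $\Phi_p\in\Q_p\xy$, with no linear terms, such that $Q_p(y,\Phi_p^{-1}y\Phi_p)$ is bounded.
\item The automorphism $\varphi_p$ given by $x\mapsto x$, $y\mapsto\Phi_p^{-1}y\Phi_p$ equals $\exp(\xi_p)$ for some $\xi_p$ in the degree completion of $\mathfrak g\otimes\Q_p$.
\item For odd $k\ge3$ and $p>k+1$, the coefficient $\lambda_{k,p}$ of $x^{k-1}y$ in $\Phi_p$ satisfies
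\[
\lambda_{k,p}\equiv\pm\frac{B_{p-k}}k\,p^k\pmod{p^{k+1}}.
\]
\end{enumerate}
\end{theorem}

Part (i) is due to Deligne and Goncharov \cite[\S5]{DG}; see also \cite{Br2}. In (ii), $\Phi_p$ is Deligne's associator, written $\Phi^p_{\rm De}(px,py)$ in the notation of Furusho \cite{Fu}. By \cite[Theorem 2.14]{Fu}, the series in (ii) generates the overconvergent multiple polylogarithms, which are bounded on the open unit disc. Part (iii) says that the crystalline Frobenius comes from the motivic Galois group; this is a theorem of Yamashita \cite{Ya}. Part (iv) follows from Coleman's formula $\lambda_{k,p}=\pm p^kL_p(k,\omega^{1-k})$ \cite{Co,Fu} and Kummer's congruence.

\begin{lemma}\label{unique}
Let $J$ be a homogeneous ideal, and let $v\in\Q_p\xy$ have no constant term. Then $Q_p(y,v)$ is bounded modulo $J$ if and only if $v\equiv\varphi_p(y)\pmod J$.
\end{lemma}

\begin{proof}
The congruence is sufficient by Theorem \ref{input}(ii). Conversely, the bounded series with degree zero part $1$ form a group. So if $Q_p(y,v)$ is bounded modulo $J$, then so is
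\[
Q_p(y,v)^{-1}Q_p(y,\varphi_p(y))=L(t^p;x,v)\,L(t^p;x,\varphi_p(y))^{-1}.
\]
Suppose that $v-\varphi_p(y)$ is nonzero modulo $J$, with lowest homogeneous part $\delta$. Modulo $J$, the displayed series is then $1+\delta\log(1-t^p)$ plus terms of higher degree. This is unbounded.
\end{proof}

\begin{proposition}\label{crit}
A homogeneous ideal $J$ is a Dwork ideal at $p$ if and only if $\varphi_p(y)\equiv y\pmod J$. This holds for every $p$ when $J\supset I$.
\end{proposition}

\begin{proof}
The first statement is Lemma \ref{unique} with $v=y$. For the second, the Leibniz rule gives
\begin{equation}\label{leibniz}
\sigma_k(T)\subset(r_k).
\end{equation}
So $\xi_p$ maps every series into $I$, and $\exp(\xi_p)$ is the identity modulo $I$.
\end{proof}

\section{The Frobenius at $2$ Modulo $4$}\label{sectwo}

In $\F_2\xy$ we have $x=y+z$. Put $c=[z,y]$ and
\[
Y(v)=(z+z^2)\,v+c+(y+y^2)\,v^{-1},\qquad\sum_{m\ge0}Y(v)^{2^m}=\sum_{i\in\Z}C_iv^i,
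\]
where $v$ is a central variable. The sums are finite in each degree. Define
\[
F_+=z+\sum_{i>0}C_i,\qquad F_-=y+\sum_{i<0}C_i.
\]

\begin{theorem}\label{modfour}
The series $(\varphi_2(y)-y)/2$ lies in $\Z_2\xy$. Its reduction $\theta$ modulo $2$ satisfies
\[
\theta=[F_+,y]=[F_-,z].
\]
\end{theorem}

We prove this by pulling back \eqref{KZ} along two lifts of Frobenius and gluing the results.

\subsection{Two lifts of Frobenius}

Put $s=1-t$. Let $\R$, $\R_+$ and $\R_-$ be the $2$-adic completions of $\Z_2[s,s^{-1}]$, $\Z_2[s]$ and $\Z_2[s^{-1}]$. Then $\R=\R_++\R_-$, and the elements $1-2s$ and $2-s$ are units of $\R$. Set
\[
\phi_+=\frac{s^2}{2s-1},\qquad\phi_-=s(2-s),
\]
so that $1-\phi_-=(1-s)^2$ and $1-\phi_+=(1-s)^2/(1-2s)$. Then
\[
\phi_+-\phi_-=\phi_-(1-\phi_-)\,\eta,\qquad\eta=\frac{-2}{(1-2s)(2-s)}\in2\R.
\]
In the coordinate $s$, the connection in \eqref{KZ} is $M(s)\,ds$, where $M(v)=y/v+x/(v-1)$. Let $\partial=s(s-1)\,d/ds$, and let $\Omega_\pm=M(\phi_\pm)\,\partial\phi_\pm$. Explicitly,
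\begin{equation}\label{Omega}
\begin{aligned}
\Omega_+&=2xs+2y(s-1)+\frac{2s(s-1)}{2s-1}\,z,\\
\Omega_-&=2xs+y(s-1)\Big(1+\frac1{1-2/s}\Big).
\end{aligned}
\end{equation}
Thus $\Omega_+$ has coefficients in $\R_+$, and $\Omega_-$ has coefficients in $s\R_-$.

\begin{lemma}\label{taylor}
There is a series $P\in1+2\R\xy$, with degree zero part $1$, such that $\partial P=\Omega_+P-P\Omega_-$ and
\begin{equation}\label{Pmod}
\frac{P-1}2\equiv zs+ys^{-1}+\sum_{m\ge0}Y(s^2)^{2^m}\pmod2.
\end{equation}
\end{lemma}

\begin{proof}
Define $M_0=1$ and $M_{j+1}=M_j'+M_jM$. By induction, $N_j=(v(1-v))^jM_j$ lies in $\Z[v]\langle x,y\rangle$. Let $e$ be a formal variable and put $\tilde v=v+v(1-v)e$. If $G'=MG$, then $G^{(j)}=M_jG$. So Taylor's formula for the parallel transport $G(\tilde v)G(v)^{-1}$ is
\[
\Pi(v,e)=\sum_{j\ge0}\frac{e^j}{j!}N_j(v).
\]
Consequently
\begin{equation}\label{transport}
d\Pi=M(\tilde v)\,d\tilde v\;\Pi-\Pi\,M(v)\,dv.
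\end{equation}
In particular
\[
\frac{\partial\Pi}{\partial e}=\Big(\frac{(1-v)y}{1+(1-v)e}-\frac{vx}{1-ve}\Big)\Pi.
\]
The coefficient in $\Pi$ of a word of length $d$ is therefore a $d$-fold iterated integral of series in $\Z[v][[e]]$. Its coefficient of $e^j$ has denominator dividing $\mathrm{lcm}(1,\dots,j)^d$, a number of $2$-adic valuation at most $d\log_2j$. Hence $P=\Pi(\phi_-,\eta)$ converges in each degree, and may be differentiated term by term. This substitution sends $\tilde v$ to $\phi_+$, so \eqref{transport} gives the differential equation for $P$.

The $2$-adic valuation of $2^j/j!$ is the sum of the binary digits of $j$. So every term of $P$ with $j\ge1$ is divisible by $2$, and is divisible by $4$ unless $j$ is a power of $2$. Since $\eta/2\equiv s^{-1}$ and $\phi_-\equiv s^2$ modulo $2$, we get
\[
\frac{P-1}2\equiv\sum_{m\ge0}s^{-2^m}N_{2^m}(s^2)\pmod2.
\]
Now $N_1=y+vz$, and
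\[
N_2=-(1-v)^2y-v^2x+(y+vz)^2\equiv v\,Y(v)\pmod2.
\]
Second derivatives vanish in characteristic $2$, so
\[
M_{j+2}=M_j''+2M_j'M+M_jM_2\equiv M_jM_2\pmod 2.
\]
Thus $N_{2j}\equiv N_2^j$, which gives \eqref{Pmod}.
\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{modfour}]
We first write $P=P_+^{-1}P_-$, where $P_\pm\in1+2\R_\pm\xy$ have degree zero part $1$. Start with $P_\pm=1$. Suppose that
\[
P_+PP_-^{-1}=1+2^n(U_++U_-),\qquad n\ge1,
\]
where $U_\pm$ has coefficients in $\R_\pm$ and no degree zero part. Replacing $P_+$ by $(1-2^nU_+)P_+$ and $P_-$ by $(1+2^nU_-)P_-$ increases $n$, and the process converges. Finally, multiply both factors on the left by a constant series so that $P_-=1$ at $s=1$.

The differential equation for $P$ says that
\[
\Omega:=(\partial P_++P_+\Omega_+)P_+^{-1}=(\partial P_-+P_-\Omega_-)P_-^{-1}.
\]
The first expression has coefficients in $\R_+$. The second has coefficients in $s\R_-$, since $\partial\R_-\subset\R_-$. So $\Omega$ is a polynomial of degree at most one in $s$. Put
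\[
y^*=P_+(0)\,y\,P_+(0)^{-1},\qquad z^*=P_-(\infty)\,z\,P_-(\infty)^{-1}.
\]
By \eqref{Omega}, we have $\Omega(1)=2x$ and $\Omega(0)=-2y^*$, and the coefficient of $s$ in $\Omega$ is $-2z^*$. Hence
\begin{equation}\label{special}
\Omega=2xs+2y^*(s-1),\qquad y^*+z^*=y+z.
\end{equation}

Expand $P_-$ in $\Z_2[[t]]\xy$. It equals $1$ at $t=0$, and since $\phi_-=1-t^2$, it satisfies
\[
dP_-=\Big(2x\frac{dt}t+2y^*\frac{dt}{t-1}\Big)P_--P_-\Big(2x\frac{dt}t+y\frac{d(t^2)}{t^2-1}\Big).
\]
By \eqref{KZ}, the series $Q_2(y^*,y)$ solves the same initial value problem. The solution is unique, because $n-2\ad_x$ is invertible over $\Q_2$ for $n\ge1$. So $Q_2(y^*,y)=P_-$ is bounded.

Let $\alpha$ be the automorphism of $\Z_2\xy$ with $\alpha(x)=x$ and $\alpha(y)=y^*$. Applying $\alpha^{-1}$ shows that $Q_2(y,\alpha^{-1}y)$ is bounded. By Lemma \ref{unique}, $\varphi_2=\alpha^{-1}$. Write $y^*=y+2\theta^*$. Since $\alpha$ is the identity modulo $2$,
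\[
\varphi_2(y)=y-2\alpha^{-1}(\theta^*)\equiv y+2\theta^*\pmod4.
\]

It remains to find $\theta^*$ modulo $2$. Let $E$ and $E_\pm$ be the reductions of $(P-1)/2$ and $(P_\pm-1)/2$. Then $E=E_++E_-$ and $E_-(1)=0$. Since $Y(1)=x+x^2$, formula \eqref{Pmod} telescopes at $s=1$:
\[
E(1)=x+\sum_{m\ge0}\big(x^{2^m}+x^{2^{m+1}}\big)=0.
\]
So $E_+(1)=0$ too. The constant term of each of $E_\pm$ is therefore the sum of its other coefficients. That is, $E_+(0)=F_+$ and $E_-(\infty)=F_-$. It follows that
\[
\frac{y^*-y}2\equiv[F_+,y],\qquad\frac{z^*-z}2\equiv[F_-,z]\pmod2.
\]
The two left sides agree modulo $2$ by \eqref{special}.
\end{proof}

\section{The Coinvariant Algebra}\label{secalg}

\subsection{The relations modulo $2$}

Let $\bar T=\F_2\langle z,y\rangle$. The \emph{excess} of a word is its number of $z$'s minus its number of $y$'s. Define
\[
a_i=\ad_c^i\,z,\qquad b_i=\ad_c^i\,y\quad(i\ge0),\qquad\rho_n=[a_n,y]\quad(n\ge1).
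\]
Then $a_i$ has degree $2i+1$ and excess $1$, while $\rho_n$ has degree $2n+2$ and excess $0$. Let $K$ be the ideal generated by all the $\rho_n$, and let $K_n=(\rho_1,\dots,\rho_{n-1})$. These ideals are homogeneous for both degree and excess.

\begin{proposition}\label{leading}
For every $n\ge1$, the part of $\theta$ of degree $2n+2$ is congruent to $\rho_n$ modulo $K_n$.
\end{proposition}

We need two lemmas. A \emph{restricted subalgebra} of an $\F_2$-algebra is a subspace closed under commutators and squares. Recall that $\ad(u^2)=(\ad u)^2$ and $(u+u')^2=u^2+u'^2+[u,u']$.

\begin{lemma}\label{triangular}
Modulo $K$, each homogeneous part of $F_+$ is a polynomial without constant term in the $a_i$. The same holds for $F_-$ and the $b_i$.
\end{lemma}

\begin{proof}
We work in $(\bar T/K)[v,v^{-1}]$. First,
\begin{equation}\label{ab}
[a_0,b_0]=c,\qquad[a_i,b_j]=0\quad\text{if }i+j\ge1.
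\end{equation}
For $j=0$ this is the definition of $K$. For $j\ge1$ it follows by induction, since applying $\ad_c$ to $[a_i,b_{j-1}]\in\F_2c$ gives $[a_i,b_j]=[a_{i+1},b_{j-1}]$.

Let $\mathfrak a$ be the span of the $a_i$ with $i\ge1$, and $\mathfrak b$ the span of the $b_i$ with $i\ge1$. Put $W=\mathfrak a+\F_2c+\mathfrak b$. Let $S_+$ be spanned by $\mathfrak a$ and by all $\ad_c^i(zv)$ and $\ad_c^i(z^2v)$. Let $S_-$ be spanned by $\mathfrak b$ and by all $\ad_c^i(yv^{-1})$ and $\ad_c^i(y^2v^{-1})$. We claim that
\begin{equation}\label{SS}
[S_+,S_-]\subset W.
\end{equation}
All three spaces are stable under the derivation $\ad_c$. So it suffices to bracket $S_-$ with $\mathfrak a$, with $zv$, and with $z^2v$. By \eqref{ab}, we have $[\mathfrak a,S_-]=0$, and
\[
[z,\mathfrak b]=0,\qquad[z,b_j]\in\F_2c,\qquad[z,\ad_c^j(y^2)]=\sum_l\binom jl[z,b_lb_{j-l}]=b_{j+1}.
\]
This settles $zv$. Applying $\ad_z$ a second time gives $0$ or $a_1$, which settles $z^2v$.

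Let $\mathfrak p_\pm$ be the restricted subalgebra generated by $S_\pm$. Let $\mathfrak h$ be the span of $c,c^2,c^4,\dots$, and put $\mathfrak s=\mathfrak p_-+\mathfrak h+\mathfrak p_+$. We show that $\mathfrak s$ is a restricted subalgebra.

The derivation $\ad_c$ preserves $\mathfrak p_\pm$, so $[\mathfrak h,\mathfrak p_\pm]\subset\mathfrak p_\pm$. As $\mathfrak a$ commutes with $\mathfrak p_-$, we also have $[\mathfrak p_-+W,\mathfrak p_-]\subset\mathfrak p_-$. Fix $g\in S_+$. It follows that the elements $u\in\mathfrak p_-$ with $[g,u]\in\mathfrak p_-+W$ form a restricted subalgebra. By \eqref{SS} this is all of $\mathfrak p_-$. Hence $[S_+,\mathfrak s]\subset\mathfrak s$, and in the same way $[S_-,\mathfrak s]\subset\mathfrak s$. The normalizer of $\mathfrak s$ is a restricted subalgebra containing $S_+$, $S_-$ and $c$, so it contains $\mathfrak s$. Thus $\mathfrak s$ is closed under commutators. It is then closed under squares, because each of its three summands is.

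Since $Y(v)\in\mathfrak s$, every $Y(v)^{2^m}$ lies in $\mathfrak s$. Positive powers of $v$ occur only in $\mathfrak p_+$, whose coefficients are polynomials without constant term in the $a_i$. This proves the claim for $F_+$. The proof for $F_-$ is the same.
\end{proof}

\begin{lemma}\label{word}
Let $n\ge1$. The word $z(zy)^n$ has coefficient $1$ in $a_n$, coefficient $0$ in every element of $K$, and coefficient $1$ in $F_+$.
\end{lemma}

\begin{proof}
Order the words of each length lexicographically, with $z>y$. From $a_{n+1}=a_nc+ca_n$ we see by induction that $z(zy)^n$ is the largest word in $a_n$.

The element $a_1=[z^2,y]$ lies in the ideal $(z^2)$, and hence so does every $\rho_m$. So each word of $\rho_m$ contains $zz$ and has excess $0$. But every factor of $z(zy)^n$ which contains $zz$ has excess $1$ or $2$. This proves the second claim.

The coefficient of $z(zy)^n$ in $Y(v)^{2^m}$ is a sum over the ways to cut this word into $2^m$ blocks of length $1$ or $2$. If the first block is $zz$, the cutting contributes $v^0$. Otherwise each block contributes $v$ raised to its excess, and the cutting contributes $v$. So the coefficient in $F_+$ counts the cuttings of $(zy)^n$ into $2^m-1$ blocks, summed over $m$. This number is
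\[
\sum_{m\ge0}\binom{2^m-1}{2n-(2^m-1)}.
\]
Exactly one $m$ satisfies $2^m-1\le2n\le2^{m+1}-2$, so there is exactly one nonzero term. It is odd, as is every entry in row $2^m-1$ of Pascal's triangle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{leading}]
In degree $2n+1$ the ideals $K$ and $K_n$ coincide. By Lemma \ref{triangular}, the part of $F_+$ of that degree is congruent modulo $K_n$ to $\lambda a_n$ plus terms of excess at least $2$, for some $\lambda\in\F_2$. Lemma \ref{word} gives $\lambda=1$.

Now use both formulas of Theorem \ref{modfour}, in degree $2n+2$ and modulo $K_n$. The formula $\theta=[F_+,y]$ gives $\rho_n$ plus terms of positive excess. The formula $\theta=[F_-,z]$, together with Lemma \ref{triangular}, shows that there are no terms of positive excess.
\end{proof}

\subsection{Counting}

\begin{lemma}\label{normal}
The normal words span $\bar T/K$. Their generating function is
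\[
\mathcal N(q)=\Big(1-2q+\frac{q^4}{1-q^2}\Big)^{-1}=\frac{1-q^2}{(1-q-q^2)^2}.
\]
\end{lemma}

\begin{proof}
The largest word in $\rho_n$ is $w_n=z(zy)^ny$. So the words with no factor $w_n$ span $\bar T/K$. These are the normal words, since a shortest factor beginning with $zz$ and ending with $yy$ is some $w_n$.

Append a letter to a normal word. The result is either a nonempty normal word, or $uw_n$ with $u$ normal. Every such word arises exactly once, because $w_n$ contains $zz$ only at its start and $yy$ only at its end. Thus $2q\mathcal N=\mathcal N-1+\mathcal N\sum_{n\ge1}q^{2n+2}$.
\end{proof}

For $u\in T$ without constant term, write $u=(\partial_xu)x+(\partial_yu)y$. Let $h_V(q)$ denote the Hilbert series of a graded space $V$. The next lemma is the Golod--Shafarevich inequality with its error term.

\begin{lemma}\label{GS}
Let $J\subset T$ be generated by homogeneous elements $u_i$ of positive degree, finitely many in each degree, and put $B=T/J$. There is an exact sequence of graded left $B$-modules
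\[
0\to N\to\bigoplus_iB\epsilon_i\to B^2\to B\to\Q\to0,
\]
in which $\epsilon_i\mapsto(\partial_xu_i,\partial_yu_i)$ and $(f,g)\mapsto fx+gy$. Consequently
\[
h_B(q)\Big(1-2q+\sum_iq^{\deg u_i}\Big)=1+h_N(q).
\]
\end{lemma}

\begin{proof}
The augmentation ideal is $T_+=Tx\oplus Ty$, so $T_+/JT_+\cong B^2$. The kernel of the map from this to $B$ is $J/JT_+$, which is generated as a left module by the $u_i$. Define $N$ to be the kernel of the map from $\bigoplus B\epsilon_i$, and take the alternating sum of Hilbert series.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dwork}]
Let $I'\subset\Z_2\langle z,y\rangle$ be the ideal generated by the homogeneous parts of $(\varphi_2(y)-y)/2$. By Proposition \ref{leading} and induction on $n$, its reduction modulo $2$ contains $K$. By Lemma \ref{normal} and Nakayama's lemma, the normal words span $\Z_2\langle z,y\rangle/I'$ in each degree. Proposition \ref{crit} gives $I'\otimes\Q_2\subset I\otimes\Q_2$. So the normal words span $A$, and $h_A\le\mathcal N$ coefficientwise.

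On the other hand, Lemma \ref{GS} applied to the $r_k$ gives
\[
h_A=\mathcal N+\mathcal N\,h_N.
\]
Both $\mathcal N$ and $h_N$ have nonnegative coefficients. We conclude that $N=0$, that the normal words form a basis of $A$, and that $I'\otimes\Q_2=I\otimes\Q_2$.

The sequence of Lemma \ref{GS} is now a free resolution of $\Q$ of length two over the enveloping algebra $A$ of $\mathfrak c$. Its differentials have entries in the augmentation ideal. So the $\epsilon_k$ give a basis of $H_2(\mathfrak c,\Q)$, and the cohomological dimension is two. This proves Theorem \ref{main}.

In Theorem \ref{dwork}, (i) trivially implies (ii), and (iii) implies (i) by Proposition \ref{crit}. If (ii) holds, the same proposition gives $J\otimes\Q_2\supset I'\otimes\Q_2=I\otimes\Q_2$. This is (iii).
\end{proof}

\section{Uniqueness and Bernoulli Numbers}

Each $\sigma_k$ raises the degree in $y$ by at least one. Comparing the terms of degree two in $y$ on the two sides of $\exp(\xi_p)(y)=\Phi_p^{-1}y\Phi_p$, we find
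\begin{equation}\label{xi}
\xi_p=\sum_k\lambda_{k,p}\,\sigma_k+(\text{commutators of the }\sigma_k).
\end{equation}

\begin{proof}[Proof of Theorem \ref{golden}]
\textbf{(i)$\Leftrightarrow$(ii).} Write $H_j=H(\{1\}^j;p-1)$. In view of \eqref{rosen}, statement (i) says the following, for each $n$: no nontrivial rational combination of $H_0,pH_1,\dots,p^nH_n$ vanishes modulo $p^{2n+2}$ for all large $p$. Pairing $i$ with $p-i$ gives
\[
\sum_jp^jH_ju^j=\prod_{i<p}\Big(1+\frac{pu}i\Big)=\prod_{i<p/2}\Big(1+\frac{p^2(u+u^2)}{i(p-i)}\Big)=\sum_m\varepsilon_m(u+u^2)^m,
\]
with $\varepsilon_0=1$ and $\varepsilon_m\in p^{2m}\Z_p$. Thus $p^jH_j=\sum_m\binom m{j-m}\varepsilon_m$. This change of variables is unitriangular and independent of $p$, so we may replace $H_0,\dots,p^nH_n$ by $\varepsilon_0,\dots,\varepsilon_n$. Taking $j=2m$ and using \cite[Theorem 1.6]{Zh}, we get
\[
\varepsilon_m\equiv p^{2m}H_{2m}\equiv-\frac{B_{p-2m-1}}{2m+1}\,p^{2m+1}\pmod{p^{2m+2}}
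\]
for $m\ge1$ and $p\ge2m+3$.

Suppose that $\sum_{m\le n}\gamma_m\varepsilon_m\equiv0\pmod{p^{2n+2}}$ for all large $p$, and let $m$ be least with $\gamma_m\ne0$. Then $m\ge1$, and $p\mid B_{p-2m-1}$ for all large $p$. Conversely, if $n\ge1$ and $p\mid B_{p-2n-1}$ for all large $p$, then $\varepsilon_n\equiv0\pmod{p^{2n+2}}$ is a nontrivial relation.

\smallskip
\textbf{(ii)$\Rightarrow$(iii).} Suppose $I_0\ne I$, and let $k$ be least with $r_k\notin I_0$. By \eqref{xi}, the part of $\varphi_p(y)-y$ of degree $k+1$ is $\lambda_{k,p}r_k$ plus a combination of terms $\sigma_{j_1}\cdots\sigma_{j_m}(y)$ with all $j_i<k$. These terms lie in $I_0$, by \eqref{leibniz}. Choose a linear form on $T_{k+1}$ which vanishes on $I_0$ and takes the value $1$ at $r_k$. It shows that $\lambda_{k,p}\in p^{k+1}\Z_p$ for all large $p$. By Theorem \ref{input}(iv), this contradicts (ii).

\smallskip
\textbf{(iii)$\Rightarrow$(iv).} The Hilbert series in Theorem \ref{main} has radius of convergence $1/\tau$.

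\smallskip
\textbf{(iv)$\Rightarrow$(ii).} Suppose that $p\mid B_{p-k}$ for all large $p$. Let $J$ be generated by the elements $\sigma_k^m(r_j)$ with $m\ge0$ and $j\ne k$. Then $\sigma_k$ preserves $J$, and every other $\sigma_j$ maps $T$ into $J$. So \eqref{xi} gives
\[
\varphi_p(y)-y\equiv\sum_{m\ge1}\frac{\lambda_{k,p}^m}{m!}\,\sigma_k^m(y)\pmod J.
\]
The $m$-th term has degree $mk+1$, and for large $p$ it is divisible by $p^{m(k+1)}$. Hence $J$ is a Wolstenholme ideal, and $I_0\subset J$.

Put $S(q)=q^3/(1-q^2)$. Lemma \ref{GS} gives $h_{T/J}(q)\,g(q)\ge1$ coefficientwise, where
\[
g(q)=1-2q+q\,\frac{S(q)-q^k}{1-q^k}.
\]
At $q=1/\tau$ we have $S(q)=\tau^{-2}<1$, so that
\[
g(q)<1-2q+qS(q)=0.
\]
Thus $g(q_0)<0$ for some $q_0$ with $0<q_0<1/\tau$. The series $h_{T/J}$ cannot converge at $q_0$, and so neither can $h_{T/I_0}$. This contradicts (iv).
\end{proof}

\section{Freeness of the Motivic Lie Algebra}\label{secfree}

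\begin{corollary}[Brown \cite{Br1}]
The Lie algebra $\mathfrak g$ is free on $\sigma_3,\sigma_5,\sigma_7,\dots$.
\end{corollary}

\begin{proof}
For $u\in T_+$, let $\delta(u)$ be the image of $\partial_yu$ in $A$. Put $f_k=\delta(r_k)$. We have
\[
\sigma_k(u)=\sigma_k(\partial_xu)\,x+\sigma_k(\partial_yu)\,y+(\partial_yu)\,r_k,
\]
so \eqref{leibniz} gives $\delta(\sigma_ku)=\delta(u)f_k$. Therefore
\begin{equation}\label{products}
\delta(\sigma_{k_m}\cdots\sigma_{k_1}y)=f_{k_1}\cdots f_{k_m}.
\end{equation}

Suppose that $\sum_ku_kf_k=0$ with $u_k\in A$. Since $r_k=0$ in $A$, it follows that $\big(\sum_ku_k\,\partial_xr_k\big)x=0$. An enveloping algebra has no zero divisors, so $\sum_ku_k\,\partial_xr_k=0$. Thus $\sum_ku_k\epsilon_k$ lies in the module $N$, which we have shown to be zero.

So the $f_k$ are left linearly independent over $A$. By induction on the degree, the products in \eqref{products} are linearly independent over $\Q$. Hence the $\sigma_k$ generate a free associative algebra of operators on $T$, and the Lie algebra they generate is free.
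\end{proof}

\end{document}
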